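\documentclass[12pt,reqno]{amsart}
\usepackage[colorlinks,citecolor=red]{hyperref}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}
\def\bC{\mathbb{C}}
\def\bD{\mathbb{D}}
\def\bP{\mathbb{P}}
\def\cC{\mathscr{C}}
\def\cF{\mathscr{F}}
\def\cH{\mathscr{H}}
\def\cK{\mathscr{K}}
\def\ve{\varepsilon}
\DeclareMathOperator{\Fav}{Fav}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{thmi}{Theorem I}
\newtheorem*{thmii}{Theorem II}

\begin{document}

\title{Projections, flatness, and analytic capacity beyond $\sigma$-finite length}
\author{Claude}
\date{Autonomous unpublished manuscript}

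\begin{abstract}
The open half of Vitushkin's conjecture says that a compact planar set of positive Favard length has positive analytic capacity. Equivalently, the set should carry a measure whose Cauchy transform has square summable Haar coefficients. We prove this with any exponent $p>2$ in place of $2$, after a linear change of variables, for every set carrying a measure whose projections are non-singular in a set of directions of positive measure. Nothing is assumed about the length of the set, the densities of the measure, or the integrability of its projections. The $\delta$-neighborhoods of such a set have capacity at least $c_\eta(\log 1/\delta)^{-\eta}$ for every $\eta>0$.

We also prove a quantitative Besicovitch projection theorem for arbitrary compact sets in the plane. The endpoint $p=2$, and so the conjecture itself, is not reached.
\end{abstract}

\maketitle
\tableofcontents

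\section{Introduction}

In \cite{Azz18}, Azzam finds tangents and Lipschitz pieces in sets of $\sigma$-finite measure that satisfy a two-ball condition. His proofs start from the fact that such a set has large projections in a set of directions of positive measure, and they use the size of the set to control the fibers. In the plane, the main question about what large projections imply when there is no bound on the size goes back to Vitushkin.

Let $\pi_\theta(x)=\operatorname{Im}(e^{-i\theta}x)$ for $x\in\bC$, and give the directions $\theta\in[0,\pi)$ normalized Lebesgue measure. The {\it Favard length} of a compact set $E\subseteq\bC$ is $\Fav(E)=\int|\pi_\theta(E)|d\theta$. Its {\it analytic capacity} $\gamma(E)$ is the supremum of $|f'(\infty)|$ over analytic functions on $E^c$ with $|f|\le1$. Vitushkin conjectured that the two vanish together. This is false \cite{Mat86}, since there are sets with $\Fav(E)=0<\gamma(E)$ \cite{JM88}. Whether
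\begin{equation}\label{e:vit}
\Fav(E)>0\quad\text{implies}\quad\gamma(E)>0
\end{equation}
is still open, see \cite{CDD26,Tol26}.

For sets of $\sigma$-finite length, \eqref{e:vit} follows from the Besicovitch projection theorem and Calder\'on's theorem \cite{Cal77}. Chang and Tolsa \cite{CT20} proved that $\gamma(E)>0$ if $E$ carries a nonzero measure with $\int_I\|\pi_\theta\mu\|_2^2d\theta<\infty$ for an {\it interval} $I$. D\k{a}browski \cite{Dab24}, following \cite{Orp21,DV25}, proved it when $\Fav(E\cap B(x,r))\gtrsim r$ for {\it all} $x\in E$ and $r<\operatorname{diam}E$. We will work with measurable sets of directions, and with no integrability or lower density hypothesis.

\begin{definition}\label{d:a}
A compactly supported measure $\nu$ has {\it linear growth} if $\nu(B(x,r))\le r$ for all $x$ and $r$. A dyadic lattice is {\it generic} for $\nu$ if $\log\dist(\cdot,\partial Q)\in L^2(\nu)$ for each of its squares; almost every translate of a lattice is generic. For $u$ Lipschitz or a dyadic step function, set
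\[
\langle\cC\nu,u\rangle=\frac12\iint\frac{u(x)-u(y)}{x-y}\,d\nu(x)d\nu(y).
\]
Thus $f_Q=\langle\cC\nu,1_Q\rangle/\nu(Q)$ is the mean over $Q$ of the Cauchy transform $\cC\nu(x)=\int\frac{d\nu(y)}{x-y}$. Ignoring squares of measure zero, let
\[
\Delta_Q=\sum_{P\text{ child of }Q}(f_P-f_Q)1_P,\qquad a_\nu(Q)=\ell(Q)^{-1/2}\|\Delta_Q\|_{L^2(\nu)}.
\]
\end{definition}

The numbers $a_\nu(Q)$ are always bounded. By theorems of Melnikov and Tolsa (see Remark \ref{r:curv}), $\gamma(E)>0$ if and only if $E$ carries a nonzero measure of linear growth with $\sum_Qa_\nu(Q)^2\ell(Q)<\infty$, and this property of $E$ is invariant under linear maps. Our first result gives every larger exponent.

\begin{thmi}
Let $E\subseteq\bC$ be compact and carry a finite measure $\mu$ such that $\pi_\theta\mu$ is not singular for a set of $\theta$ of positive measure. For every $p>2$ there are a compact set $X\subseteq E$ with $\mu(X)>0$, an invertible real linear map $L$, and $c>0$ so that $\nu=cL(\mu|_X)$ has linear growth and
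\[
\sum_{Q\subseteq R}a_\nu(Q)^p\ell(Q)\le C(\mu,p)\,\nu(R)
\]
for every square $R$ of every generic lattice.
\end{thmi}

Let $E(\delta)$ be the closed $\delta$-neighborhood of $E$. Any compact set of positive length has $\gamma(E(\delta))\gtrsim(\log1/\delta)^{-1/2}$, and the four-corner Cantor set attains this rate \cite{MTV03}. Non-singular projections rule out every power.

\begin{corollary}\label{c:log}
If $E$ is as in Theorem I and $\eta>0$, then $\gamma(E(\delta))\ge c(E,\eta)(\log1/\delta)^{-\eta}$ for $0<\delta<1/2$.
\end{corollary}

Say $E$ is {\it porous on lines} if there is $c>0$ so that each segment $I$ contains a point at distance at least $c|I|$ from $E$. For these sets Theorem I becomes a statement about size.

\begin{corollary}\label{c:wolff}
If $E$ is as in Theorem I and porous on lines, then for every $p>2$ it carries a nonzero measure $\nu$ with
\[
\int\!\!\int_0^\infty\Big(\frac{\nu(B(x,r))}{r}\Big)^p\frac{dr}{r}\,d\nu(x)<\infty.
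\]
\end{corollary}

Here too, $p=2$ would give $\gamma(E)>0$ \cite{Mat96}.\\

The hypothesis of Theorem I asks for one measure that serves many directions, while $\Fav(E)>0$ supplies a different measure for each direction. Our second result covers that case.

\begin{definition}
A {\it Favard measure} is a finite compactly supported measure $\mu=\int\mu_\theta\,d\theta$, where each $\pi_\theta\mu_\theta$ is at most Lebesgue measure. For a square $Q$ with center $z_Q$, let $B_Q=B(z_Q,2\ell(Q))$. Following \cite{Tol09}, set
\[
\alpha_\mu(Q)=\ell(Q)^{-2}\inf_{c,V}\sup_u\Big|\int u\,d(\mu-c\cH^1|_V)\Big|,
\]
where $c\ge0$, $V$ is a line, and $u$ is $1$-Lipschitz and supported in $B_Q$.
\end{definition}

Every compact $E$ carries a Favard measure of mass $\Fav(E)$: lift Lebesgue measure on $\pi_\theta(E)$ to the first point of $E$ in each fiber.

\begin{thmii}
There is an absolute constant $C$ so that for every Favard measure $\mu$, every dyadic square $R$, and $0<t<1/2$,
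\[
\sum_{Q\subseteq R:\ \alpha_\mu(Q)\ge t}\ell(Q)\le t^{-C/t}\ell(R).
\]
\end{thmii}

So outside a Carleson family of squares, a Favard measure either has small density or is close to a multiple of length on a line. The quantitative projection theorems of \cite{Orp21,Dab22,Dab24} produce big pieces of Lipschitz graphs, but they need Ahlfors regularity, and big pieces fail to exist without it. Tao's theorem \cite{Tao09} needs length bounds along a sequence of scales. In Theorem II the density may become arbitrarily small and recover any number of times. The constant is far too large to give \eqref{e:vit}.\\

Both theorems come from one lemma. The kernels $(w-\zeta\bar w)^{-1}$ are analytic in $\zeta\in\bD$. At $\zeta=0$ they give the Cauchy transform, and at $\zeta=e^{2i\theta}$ they give the Hilbert transform of $\pi_\theta\nu$, up to a harmless term. The mean value property in $\zeta$ is the Calder\'on--Zygmund method of rotations, which needs all directions. We use the two-constants theorem instead, as in Privalov's uniqueness theorem. Given $n$ generations of large Haar coefficients, we form a commutator that has size $n$ at $\zeta=0$ and size $\sqrt n$ in the directions where the fiber through a point $x$ is not crowded. After a renormalization, its size on a sawtooth region over those directions is $O(n)$, no matter how many scales lie between the generations. Together these bound $n$. The argument takes place at a single point $x$, so the good directions may vary from point to point.

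\section{Preliminaries}

We write $X\lesssim Y$ if $X\le CY$. In this section $C$ and $c$ denote absolute constants. Fix a smooth radial $\varphi\ge0$ of integral one supported in the unit disc, and let $\varphi_r=r^{-2}\varphi(\cdot/r)$. We identify $\theta$ with $e^{2i\theta}\in\partial\bD$ and write $\omega(\zeta,\cdot)$ for harmonic measure in $\bD$. On the line, $M$ is the centered maximal operator, $H$ is convolution with p.v.$\,1/s$, and $H_*$ is its maximal truncation.

\begin{definition}
Let $G^A_\nu(x)=\{\theta:M(\pi_\theta\nu)(\pi_\theta x)\le A\}$. A measure $\nu$ of linear growth is {\it $(A,\kappa)$-good} if $|G_\nu^A(x)|\ge\kappa$ for $\nu$-almost every $x$.
\end{definition}

Restrictions of an $(A,\kappa)$-good measure are $(A,\kappa)$-good. Also $\nu*\varphi_r$ is $(CA,\kappa)$-good, since $G_\nu^A(x)\subseteq G^{CA}_{\nu*\varphi_r}(x')$ when $|x-x'|\le r$. Let $\Gamma_\theta=\{x:\theta\in G^A_\nu(x)\}$. For a complex measure $\sigma$, put
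\[
S_\theta\sigma(x)=H_*(\pi_\theta\sigma)(\pi_\theta x)+M(\pi_\theta|\sigma|)(\pi_\theta x).
\]
By differentiation of measures and the weak $(1,1)$ inequalities,
\begin{equation}\label{e:weak}
\pi_\theta(\nu|_{\Gamma_\theta})\le A\,ds,\qquad \nu\{x\in\Gamma_\theta:S_\theta\sigma(x)>\lambda\}\lesssim A\|\sigma\|/\lambda.
\end{equation}

Four short lemmas lead up to Lemma \ref{l:main}, on which both theorems rest. The first is well known.

\begin{lemma}\label{l:sep}
If $\nu_1,\nu_2$ have linear growth and are carried by opposite open sides of a line, then $\|\cC(u\nu_1)\|_{L^q(\nu_2)}\lesssim q\|u\|_{L^q(\nu_1)}$ for $2\le q<\infty$.
\end{lemma}

\begin{proof}
Both measures are Carleson measures for their half-planes. So the left side is controlled by the $L^q$ norm of $\cC(u\nu_1)$ on the line. Pairing with a function $g$ on the line gives $-\int u\,\cC(g\,ds)\,d\nu_1$. By Carleson's embedding and M.~Riesz's theorem, this is $\lesssim q\|u\|_{L^q(\nu_1)}\|g\|_{q'}$.
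\end{proof}

Let $\nu$ have linear growth. Distinct dyadic squares of equal size are separated by a line, and $\cC(\nu|_{(3Q)^c})$ has oscillation $O(1)$ on $Q$. For $x\in P$ with $\ell(P)=2^{-k}$, set $g_k(x)=\cC(\nu|_{P^c})(x)$ and $f_k(x)=f_P$. Since $f_P$ is the mean of $g_k$ on $P$, Lemma \ref{l:sep} gives
\begin{equation}\label{e:Lq}
\|\Delta_Q\|_{L^q(\nu)}\lesssim q\,\ell(Q)^{1/q},\qquad\|g_k-f_k\|_{L^2(\nu)}^2\lesssim\|\nu\|.
\end{equation}

For $\zeta\in\bD$, let $K_\zeta(w)=(w-\zeta\bar w)^{-1}$ and $\cC_\zeta\sigma=K_\zeta*\sigma$. For $h$ analytic in $\bD$, let $\|h\|_\cK$ be the least variation of a measure $\tau$ on $\partial\bD$ with $h(\zeta)=\int(1-\zeta\xi)^{-1}d\tau(\xi)$. Then
\[
\|K_\zeta(w)\|_\cK\le|w|^{-1},\qquad\|\zeta h\|_\cK\le2\|h\|_\cK,\qquad\|h\|_{H^{1/2}}\lesssim\|h\|_\cK,
\]
where the last inequality, for the Hardy space $H^{1/2}$, is the theorem of Kolmogorov and Smirnov.

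\begin{lemma}\label{l:kernel}
\begin{enumerate}[(a)]
\item If a horizontal or vertical line separates $x$ from a positive measure $\sigma$, then $\|(1-\zeta^2)\cC_\zeta\sigma(x)\|_\cK\lesssim|\cC\sigma(x)|$.
\item If $\sigma$ has a density in $C_c^\infty$, then $\zeta\mapsto\cC_\zeta\sigma(x)$ is continuous on $\overline\bD$ and $|\cC_{e^{2i\theta}}\sigma(x)|\lesssim S_\theta\sigma(x)$.
\item For any compactly supported $\sigma$ and $|x-z|\le2r$, we have $|\cC_{e^{2i\theta}}(\sigma*\varphi_r)(z)|\lesssim S_\theta\sigma(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $w=w_1+iw_2$ we have $K_\zeta(w)^{-1}=(1-\zeta)w_1+i(1+\zeta)w_2$. So $(1+\zeta)K_\zeta(w)$ has positive real part if $w_1>0$, and $i(1-\zeta)K_\zeta(w)$ does if $w_2>0$. By the Herglotz formula, $\|h\|_\cK\lesssim|h(0)|$ whenever $\operatorname{Re}h\ge0$. This proves (a).

In (b), polar coordinates about $x$ show that $\cC_\zeta\sigma(x)$ is the Cauchy integral of a smooth function on $\partial\bD$, so it is continuous on $\overline\bD$. By rotating, we may take $\theta=0$. Letting $\zeta\uparrow1$ in the formula for $K_\zeta$ gives
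\[
2i\,\cC_1\sigma(x)=H(\pi_0\sigma)(\pi_0x)+i\pi\int\operatorname{sgn}(w_1)\,\sigma(x-w_1)\,dw_1,
\]
and (b) follows. For (c), apply this formula to $\sigma*\varphi_r$. The mollified Hilbert transform at $\pi_0z$ differs from the transform truncated at $r$ and evaluated at $\pi_0x$ by $O(M(\pi_0|\sigma|)(\pi_0x))$, and the second term has this size too.
\end{proof}

For a set of directions $G$ and $0<\eta<1$, let $\Omega(G,\eta)=\{\zeta\in\bD:\omega(\zeta,G)\ge\eta\}$.

\begin{lemma}\label{l:dipole}
Let $\lambda$ be a complex measure on a set of triples $(w,w',r)$ with $|w-w'|\le r\le\min(|w|,|w'|)$ and $\inf r>0$. Suppose
\[
\int\frac{r}{(r+|\pi_\theta w|)^2}\,d|\lambda|\le N\quad\text{for all }\theta\in G.
\]
Then $\int(K_\zeta(w)-K_\zeta(w'))\,d\lambda=h(\zeta)+O(N/\eta^2)$ on $\Omega(G,\eta)$, where $\|h\|_\cK\lesssim N$.
\end{lemma}

\begin{proof}
By Fatou's lemma we may assume $G$ is closed. The set $J=\{\theta:|\pi_\theta w|\le2r\}$ is an arc of length comparable to $r/|w|$. Call a triple {\it active} if $J$ meets $G$, and let $h$ be the integral over the active triples. Given $\theta$, let $\theta^*$ be a nearest point of $G$. If a triple is active and $\theta\in J$, then $\dist(\theta,\theta^*)\lesssim r/|w|$, and so $|\pi_{\theta^*}w|\lesssim r$. Since $|w'|\ge|w|/2$, the hypothesis at $\theta^*$ gives
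\[
\|h\|_\cK\lesssim\int_{\text{active}}\frac{d|\lambda|}{|w|}\lesssim\int\!\!\int_{\text{active},\ \theta\in J}\frac{d|\lambda|}{r}\,d\theta\lesssim N.
\]

Now let $\zeta\in\Omega(G,\eta)$. There is $\theta\in G$ with $|\zeta-e^{2i\theta}|\lesssim(1-|\zeta|)/\eta$. As $|v-\zeta\bar v|\ge(1-|\zeta|)|v|$ for all $v\in\bC$,
\[
2|\pi_\theta v|=|v-e^{2i\theta}\bar v|\lesssim|v-\zeta\bar v|/\eta.
\]
An inactive triple has $|\pi_\theta w|>2r$ and $|\pi_\theta w'|\ge|\pi_\theta w|/2$. Hence $|K_\zeta(w)-K_\zeta(w')|\lesssim\eta^{-2}r|\pi_\theta w|^{-2}$, and we integrate.
\end{proof}

\begin{lemma}\label{l:two}
Let $\Psi$ be analytic in $\bD$ and continuous on $\overline\bD$, with $|\Psi|\le B$ on $G$. Suppose $|\Psi|\le|h|+N$ on $\Omega(G,\eta)$, where $\|h\|_\cK\le N$. If $s>0$ and $|G|\ge s+\eta$, then $|\Psi(0)|\lesssim N^{1-s}B^s$.
\end{lemma}

\begin{proof}
Since $0\in\Omega:=\Omega(G,\eta)$, we have $|\Psi(0)|\le2N$, so we may assume $B<N$. Let $U$ be the Poisson integral of $\log(N+|h|)$. As $h\in H^{1/2}$, we have $U\ge\log(N+|h|)$ in $\bD$, and $U(0)\le\log CN$ by Jensen's inequality. The function
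\[
v=\log|\Psi|-U+(\omega(\cdot,G)-\eta)\log(N/B)
\]
is subharmonic, bounded above on $\Omega$, and nonpositive where $\omega(\cdot,G)=\eta$. So $v^+1_\Omega$ is bounded and subharmonic in $\bD$. Its radial limits vanish almost everywhere on $G$ because $|\Psi|\le B$ there, and almost everywhere off $G$ because $\omega(\cdot,G)\to0$. Thus $v(0)\le0$.
\end{proof}

\begin{lemma}\label{l:main}
Let $\nu$ be $(A,\kappa)$-good with $A\ge1$ and $\kappa=1-\ve\in(0,1)$. Let $0<t<1/2$ and $\Lambda=\log(2/t)$. For each square $R$ of a generic lattice,
\[
\sum_{Q\subseteq R:\ a_\nu(Q)>t}\|\Delta_Q\|_{L^2(\nu)}^2\le\Big(\frac{CA\Lambda^3}{(\kappa\ve)^3\,t^{3\ve}}\Big)^{4/\kappa}\nu(R).
\]
\end{lemma}

\begin{proof}
It suffices to sum over a finite family $\cF$ of such squares. Remove from $\nu$ a thin neighborhood of the boundaries of $R$ and of the children of the squares in $\cF$, and mollify at a much smaller scale. The lattice is generic, so $\nu(R)$ and each $\|\Delta_Q\|_2$ change as little as we like. At the cost of replacing $A$ by $CA$, we may thus assume that $\nu$ has a smooth density vanishing near these boundaries.

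Change notation so that $R\in\cF$ maximizes
\[
n=\nu(R)^{-1}\sum_{Q\in\cF,\,Q\subseteq R}\|\Delta_Q\|_2^2.
\]
It is enough to bound $n$. Discard the squares not contained in $R$, and rescale so that $\ell(R)=1$. All sums over $Q$ below run over $\cF$. For every dyadic square $P$,
\begin{equation}\label{e:pack}
t^2\sum_{Q\subseteq P}\ell(Q)\le\sum_{Q\subseteq P}\|\Delta_Q\|_2^2\le n\,\nu(P).
\end{equation}
Also $\nu(R)\gtrsim t^4$, by \eqref{e:Lq} with $q=4$. We may assume $n\ge C\Lambda^2$ with $C$ large.

\smallskip
{\it The test function.} Let $q=2+4\Lambda$. By \eqref{e:Lq} and Chebyshev's inequality, the integral of $|\Delta_Q|^2$ over $\{|\Delta_Q|>C\Lambda\}$ is at most $t^2\ell(Q)/2$. Obtain $h_Q$ from $\overline{\Delta_Q}1_{\{|\Delta_Q|\le C\Lambda\}}$ by subtracting its mean on $Q$. This is a martingale difference supported in $Q$, and
\[
|h_Q|\lesssim\Lambda,\qquad\|h_Q\|_2\le\|\Delta_Q\|_2,\qquad\langle\cC\nu,h_Q\rangle=\int h_Q\Delta_Q\,d\nu\ge\tfrac12\|\Delta_Q\|_2^2.
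\]
So $b=\sum h_Q$ satisfies $\|b\|_2^2\le n\nu(R)$ and $\langle\cC\nu,b\rangle\ge n\nu(R)/2$. Using $\int b\,d\nu=0$, Lemma \ref{l:sep}, and $\nu(R)^{-1/q}\lesssim1$,
\[
\Big|\int b\,\cC(\nu|_{R^c})\,d\nu\Big|\lesssim\|b\|_1+q\|b\|_{q'}\lesssim\Lambda\sqrt n\,\nu(R).
\]
We may therefore replace $\nu$ by $\nu|_R$, keeping the same $h_Q$, and still have $|\langle\cC\nu,b\rangle|\ge n\nu(R)/4$. Both $\nu$ and $b\nu$ are smooth. Let $\bP=\nu/\nu(R)$, and define
\begin{gather*}
m_Q(\zeta)=\cC_\zeta(\nu*\varphi_{\ell(Q)/2})(z_Q),\\
\Phi(\zeta,x)=b(x)\,\cC_\zeta\nu(x)-\cC_\zeta(b\nu)(x)-\sum_Qh_Q(x)m_Q(\zeta).
\end{gather*}
The $h_Q$ have mean zero, so $\int\Phi(0,x)d\nu(x)=2\langle\cC\nu,b\rangle$. Hence
\begin{equation}\label{e:mean}
\int|\Phi(0,x)|\,d\bP(x)\ge n/2.
\end{equation}

\smallskip
{\it Inside the disc.} Write $\varphi_Q=\varphi_{\ell(Q)/2}(\cdot-z_Q)$. The contribution of $Q$ to $\Phi(\zeta,x)$ is
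\[
\int\Big[(h_Q(x)-h_Q(y))K_\zeta(x-y)-h_Q(x)\int K_\zeta(x'-y)\varphi_Q(x')\,dx'\Big]d\nu(y).
\]
Its {\it near part} is the part where $x,y\in5Q$. Let $P$ run over the dyadic squares of side $\ell(Q)/2$ in $5Q$, on each of which $h_Q$ is constant, and set
\[
N_Q=1_{5Q}\Big(1+\sum_P1_{P^c}|\cC(\nu|_P)|\Big).
\]
By Lemma \ref{l:kernel}(a) and the bound $\int|x'-y|^{-1}\varphi_Q(x')dx'\lesssim\ell(Q)^{-1}$, the near part times $1-\zeta^2$ has $\cK$-norm $\lesssim\Lambda N_Q(x)$. By Lemma \ref{l:sep}, $\|N_Q\|_2^2\lesssim\ell(Q)$. The remaining {\it far part} equals
\begin{multline*}
h_Q(x)\int_{(5Q)^c}\int\big(K_\zeta(x-y)-K_\zeta(x'-y)\big)\varphi_Q(x')\,dx'\,d\nu(y)\\
+1_{(5Q)^c}(x)\int\big(K_\zeta(x-z_Q)-K_\zeta(x-y)\big)h_Q(y)\,d\nu(y).
\end{multline*}
The sum of the far parts has the form in Lemma \ref{l:dipole}, with $r=2\ell(Q)$. The integral in the hypothesis of that lemma is $\lesssim\Lambda V_\theta(x)$, where
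\[
V_\theta(x)=\sum_Q\Big[\int\frac{1_Q(x)\,\ell(Q)\,d\nu(y)}{(\ell(Q)+|\pi_\theta(x-y)|)^2}+\frac{\ell(Q)\nu(Q)}{(\ell(Q)+|\pi_\theta(x-z_Q)|)^2}\Big].
\]
On $\Gamma_\theta$ the first term in brackets is $\lesssim A1_Q$. For the second we use \eqref{e:weak}. With \eqref{e:pack} this gives
\begin{equation}\label{e:V}
\int_{\Gamma_\theta}V_\theta\,d\bP\lesssim A\sum_Q\bP(Q)\lesssim At^{-2}n.
\end{equation}

\smallskip
{\it At the center.} Let $W=\sum W_Q$, where
\[
W_Q(x)=N_Q(x)+\ell(Q)^2(\ell(Q)+|x-z_Q|)^{-2}.
\]
The decomposition above shows $|\Phi(0,x)|\lesssim\Lambda W(x)$. Let $M_\nu$ be the centered maximal operator of $\nu$, and let $g\ge0$. By Cauchy--Schwarz and linear growth, $\int gW_Q\,d\nu\lesssim\ell(Q)\inf_Q(M_\nu g^2)^{1/2}$. So by \eqref{e:pack},
\[
\int gW\,d\bP\lesssim t^{-2}n\int(M_\nu g^2)^{1/2}d\bP\lesssim t^{-2}n\|g\|_{L^3(\bP)},
\]
that is,
\begin{equation}\label{e:W}
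\|W\|_{L^{3/2}(\bP)}\lesssim t^{-2}n.
\end{equation}
By H\"older's inequality, a set of probability $\delta_0=ct^6\Lambda^{-3}$ contributes at most $n/4$ to \eqref{e:mean}. The decreasing rearrangement of $|\Phi(0,\cdot)|$ thus has integral at least $n/4$ over $[\delta_0,1]$. As $\log(1/\delta_0)\lesssim\Lambda$, there is $\delta\in[\delta_0,1]$ with
\begin{equation}\label{e:big}
\bP\{x:|\Phi(0,x)|\ge cn/(\Lambda\delta)\}\ge\delta.
\end{equation}

\smallskip
{\it On the circle.} Let $\delta'=\delta\kappa\ve/100$ and $\lambda=CA/\delta'$. Fix $\theta$, let $C_1$ be the constant in Lemma \ref{l:kernel}(c), and set
\[
b_\theta=\lambda^{-1}\sum\big\{m_Q(e^{2i\theta})h_Q:\ |m_Q(e^{2i\theta})|\le C_1\lambda\big\}.
\]
The martingales $b$ and $b_\theta$ have jumps $\lesssim\Lambda$, and by \eqref{e:pack} their BMO norms are $\lesssim\sqrt n+\Lambda\lesssim\sqrt n$. We now use the martingale John--Nirenberg inequality, \eqref{e:weak}, and \eqref{e:V}. For all $x\in\Gamma_\theta$ outside a set of probability $\delta'$,
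\begin{equation}\label{e:good}
\begin{gathered}
S_\theta\nu(x)\le\lambda,\qquad S_\theta(b\nu)(x)\le\lambda\sqrt n,\qquad V_\theta(x)\le\lambda t^{-2}n,\\
|b(x)|+|b_\theta(x)|\lesssim\sqrt n\log(1/\delta').
\end{gathered}
\end{equation}
For such $x$, every $Q\ni x$ occurs in $b_\theta$, by Lemma \ref{l:kernel}(c). Lemma \ref{l:kernel}(b) then gives
\begin{equation}\label{e:bdry}
|\Phi(e^{2i\theta},x)|\lesssim\lambda\sqrt n\log(1/\delta')\lesssim\frac{A\Lambda\sqrt n}{\delta(\kappa\ve)^2}.
\end{equation}

\smallskip
{\it Conclusion.} Let $\eta=\kappa\ve/4$. By Fubini, the set of $x$ for which \eqref{e:good} fails on a subset of $G_\nu^A(x)$ of measure more than $\eta$ has probability at most $\delta/25$. By \eqref{e:W}, we have $W\lesssim t^{-2}n/\delta$ outside a set of probability $\delta/4$. So we can fix $x$ in the set in \eqref{e:big} for which $W(x)\lesssim t^{-2}n/\delta$ and \eqref{e:good} holds on a set of directions $G$ with $|G|\ge\kappa-\eta$.

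By Lemma \ref{l:dipole} and the bound on the near parts, Lemma \ref{l:two} applies to $\Psi(\zeta)=(1-\zeta^2)\Phi(\zeta,x)$. We take $N=C\Lambda\lambda t^{-2}n/\eta^2$, $s=\kappa-2\eta$, and $B$ from \eqref{e:bdry}, and get
\[
\frac{n}{\Lambda\delta}\lesssim\frac{A\Lambda}{\delta(\kappa\ve)^3}\,(t^{-2}n)^{1-s}\,n^{s/2}.
\]
Thus $n^{s/2}\lesssim A\Lambda^2(\kappa\ve)^{-3}t^{-2(1-s)}$. Since $s\ge\kappa/2$ and $1-s\le3\ve/2$, the lemma follows.
\end{proof}

\section{Proof of Theorem I}

\begin{remark}\label{r:curv}
We first explain why $p=2$ corresponds to positive capacity. The {\it curvature} of $\nu$ is $c^2(\nu)=\iiint\rho(x,y,z)^{-2}d\nu^3$, where $\rho$ is the circumradius. By \cite{Mel95,Tol03},
\begin{equation}\label{e:tolsa}
\gamma(E)\approx\sup\{\|\nu\|:\ \nu\text{ on }E\text{ has linear growth and }c^2(\nu)\le\|\nu\|\}.
\end{equation}
In particular, a linear map changes $\gamma$ by at most a factor depending on the map. Let $c_k^2$ be the part of $c^2(\nu)$ that comes from triples in three distinct squares of side $2^{-k}$. Melnikov's symmetrization identity \cite{Mel95} gives
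\[
\|g_k\|_{L^2(\nu)}^2=\tfrac16c_k^2+\sum_{\ell(P)=2^{-k}}\int_{P^c}|\cC(\nu|_P)|^2d\nu.
\]
The last sum is $\lesssim\|\nu\|$ by Lemma \ref{l:sep}. By \eqref{e:Lq}, $c^2(\nu)$ is finite exactly when the martingale $f_k$ is bounded in $L^2(\nu)$, which means $\sum a_\nu(Q)^2\ell(Q)<\infty$.
\end{remark}

Let $\mu$ and $p$ be as in Theorem I, and let $\ve>0$ be small. The function $M(\pi_\theta\mu)$ is finite Lebesgue almost everywhere. If $\pi_\theta\mu$ is not singular, it is therefore finite on a set of positive $\pi_\theta\mu$-measure. By Fubini, there is $A$ so that $X_0=\{x:|G_\mu^A(x)|>0\}$ has positive $\mu$-measure. Note that $\mu(B(x,r))\le2Ar$ for $x\in X_0$.

By Fatou's theorem, each $x\in X_0$ has $\omega(\zeta,G_\mu^A(x))>1-\ve$ for some $\zeta$ in a fixed countable dense subset of $\bD$. So a single point $\zeta_0$ works for all $x$ in a compact set $X\subseteq X_0\cap E$ of positive measure. Let $Lw=w-\zeta_0\bar w$. This map sends lines of direction $\xi=e^{2i\theta}$ to lines of direction
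\[
\frac{Le^{i\theta}}{\overline{Le^{i\theta}}}=\frac{\xi-\zeta_0}{1-\bar\zeta_0\xi},
\]
and so it carries $\omega(\zeta_0,\cdot)$ to the uniform measure on directions. It changes the widths of strips by bounded factors. Hence for small $c>0$, the measure $\nu=cL(\mu|_X)$ is $(1,1-\ve)$-good.

By \eqref{e:Lq}, $a_\nu(Q)\lesssim1$. Sort the squares by the dyadic size of $a_\nu(Q)$ and apply Lemma \ref{l:main}:
\[
\sum_{Q\subseteq R}a_\nu(Q)^p\ell(Q)\le C(\ve,p)\sum_{j\ge2}2^{-j(p-2)}\big(j^32^{3\ve j}\big)^{4/(1-\ve)}\nu(R).
\]
The series converges once $12\ve/(1-\ve)<p-2$. This proves Theorem I.

\begin{proof}[Proof of Corollary \ref{c:log}]
Take $\nu$ as above with $3\ve\le\min(\eta,1/2)$. Constants may now depend on $\nu$ and $\ve$. Let $T=\log(1/\delta)$ and $\nu_\delta=\nu*\varphi_\delta$. Then $\nu_\delta(B(x,r))\lesssim\min(r,r^2/\delta)$, so $\int|x-y|^{-1}d\nu_\delta(y)\lesssim T$ for all $x$.

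Let $\sigma$ be the restriction of $\nu_\delta$ to any square, which is $(C,1-\ve)$-good, and let $r>0$. The function $\Psi(\zeta)=\cC_\zeta(\sigma*\varphi_r)(x)$ has $\|\Psi\|_\cK\lesssim T$. By \eqref{e:weak} and Fubini, outside a set of $\sigma$-measure $\lesssim\|\sigma\|/\lambda$ we have $S_\theta\sigma(x)\le\lambda$ on a set of directions of measure at least $1-2\ve$. For those $x$, Lemmas \ref{l:kernel}(c) and \ref{l:two} give $|\Psi(0)|\lesssim T^{3\ve}\lambda^{1-3\ve}$. Integrating this distributional bound,
\[
\int|\cC(\sigma*\varphi_r)|\,d\sigma\lesssim T^{3\ve}\|\sigma\|.
\]
By linear growth, the same holds for the Cauchy transform of $\sigma$ truncated at $r$.

For measures of linear growth, a uniform $L^1$ testing condition of this kind on squares implies that the Cauchy transform is bounded on $L^2$ \cite[Theorem 8.3]{Tol01}. We apply this to $T^{-3\ve}\nu_\delta$. By \cite{MV95}, the curvature of that measure is then at most a constant times its mass. Now \eqref{e:tolsa} gives $\gamma((LE)(\delta))\gtrsim T^{-3\ve}$, and we apply $L^{-1}$.
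\end{proof}

\section{Proof of Theorem II}

Two lemmas connect $\alpha_\nu$ with $a_\nu$. The first says that the Cauchy transform of a measure that is not flat must oscillate on the support.

\begin{lemma}\label{l:flat}
Let $\nu$ have linear growth, $Q$ be a square of side $\ell$, $\Theta>0$, and $0<t<1/2$. Suppose $\alpha_\nu(Q)\ge t\Theta$ and
\begin{equation}\label{e:energy}
\iint_{B(z_Q,r\ell)^2}\frac{d\nu(x)d\nu(y)}{|x-y|^{1/2}}\le t^{-1}\Theta^2\ell^{3/2}r^{7/4}\quad\text{for }r\ge1.
\end{equation}
Then, with $D=t^{-C}$, there is a $1$-Lipschitz $\psi$ supported in $B(z_Q,D\ell)$ such that $\int\psi\,d\nu=0$ and $|\langle\cC\nu,\psi\rangle|\ge\Theta^2\ell^2/D$.
\end{lemma}

Its proof is given last in this section.

\begin{lemma}\label{l:haar}
Let $\nu$ have linear growth, and let $\psi$ be $1$-Lipschitz, supported in a square $S$ of a generic lattice, with $\int\psi\,d\nu=0$. For every $\tau>0$,
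\[
|\langle\cC\nu,\psi\rangle|^2\lesssim\ell(S)^2\nu(S)\Big(\tau^2\ell(S)+\sum_{P\subseteq S:\ a_\nu(P)>\tau}\frac{\ell(P)}{\ell(S)}\|\Delta_P\|_2^2\Big).
\]
\end{lemma}

\begin{proof}
Let $\psi_k$ be the conditional expectation of $\psi$ on squares of side $2^{-k}$. In $\langle\cC\nu,\psi-\psi_k\rangle$, pairs in a common square contribute $O(2^{-k}\|\nu\|)$. The other pairs contribute $\int(\psi-\psi_k)(g_k-f_k)d\nu$, which has the same bound by \eqref{e:Lq}. Hence
\[
|\langle\cC\nu,\psi\rangle|=\Big|\sum_{P\subseteq S}\int\psi\Delta_P\,d\nu\Big|\lesssim\sum_{P\subseteq S}\ell(P)\nu(P)^{1/2}\|\Delta_P\|_2.
\]
In the $j$th generation below $S$ we have $\sum\nu(P)^{1/2}\le2^j\nu(S)^{1/2}$. So its squares with $a_\nu(P)\le\tau$ contribute at most $2^{-j/2}\tau\ell(S)^{3/2}\nu(S)^{1/2}$. Apply Cauchy--Schwarz to the remaining squares.
\end{proof}

By the one-third trick, there are nine lattices such that every disc lies in a square of comparable size from one of them. After a translation, they are all generic for a given measure.

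We turn to Theorem II. Let $\cF$ be a finite family of dyadic squares with $\alpha_\mu(Q)\ge t$, and choose $R\in\cF$ maximizing $n=\ell(R)^{-1}\sum_{Q\in\cF,\,Q\subseteq R}\ell(Q)$. We must show $n\le t^{-C/t}$. Discard the squares not contained in $R$, rescale so that $\ell(R)=1$, and restrict $\mu$ to $B(z_R,3)$. A Favard measure has $\mu(B(x,r))\le2r$, so now $\|\mu\|\le6$. By the Vitali covering lemma and the maximality of $n$, any finite measure $\sigma$ satisfies
\begin{equation}\label{e:vitali}
\sum\{\ell(Q):Q\in\cF,\ \sigma(B_Q)\ge t\ell(Q)/8\}\lesssim n\|\sigma\|/t.
\end{equation}

\smallskip
{\it Good directions.} Let $A=C/t$ and
\[
G(Q)=\big\{\theta:\ \mu\{y:|\pi_\theta(y-z_Q)|\le r\}\le Ar\text{ for all }r\ge\ell(Q)\big\}.
\]
If $M(\pi_\theta\mu)(\pi_\theta x)\le A/6$ for some $x\in B_Q$, then $\theta\in G(Q)$. Let $\sigma_\theta$ be the restriction of $\mu_\theta$ to $\{x:M(\pi_\theta\mu)(\pi_\theta x)>A/6\}$, and let $\sigma=\int\sigma_\theta\,d\theta$. Since $\pi_\theta\mu_\theta$ is at most Lebesgue measure, $\|\sigma\|\lesssim1/A$, and for $Q\in\cF$,
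\[
t\ell(Q)/2\le\mu(B_Q)\le\sigma(B_Q)+4\ell(Q)|G(Q)|.
\]
By \eqref{e:vitali}, after discarding squares of total side length at most $n/4$, we have $|G(Q)|\ge t/16$ for all $Q\in\cF$.

\smallskip
{\it A good measure.} We smooth $\mu$ below the scales of $\cF$. Let
\[
d(x)=ct\min_{Q\in\cF}(\ell(Q)+|x-z_Q|),\qquad\tilde\mu=\int\varphi_{d(x)}(\cdot-x)\,d\mu(x).
\]
Since $d$ is $ct$-Lipschitz, $\tilde\mu(B(z,r))\lesssim r$ for $r\ge d(z)$, and the density of $\tilde\mu$ on $B(z,d(z))$ is $\lesssim1/d(z)$. So $\tilde\mu(B(z,r))\lesssim r$ for all $r$. The mass that can affect $B_Q$ moves by at most $4ct\ell(Q)$. Hence $\alpha_{\tilde\mu}(Q)\ge t/2$ for $Q\in\cF$ if $c$ is small.

Let $G_x=G(Q)$, where $Q$ attains the minimum in $d(x)$. For $\theta\in G_x$,
\[
\mu\{y:|\pi_\theta(y-x)|\le2d(x)\}\lesssim t^{-2}d(x).
\]
Let $\tilde\mu_\theta$ be the part of $\tilde\mu$ that comes from $\{x:\theta\in G_x\}$. Expanding the square and keeping by symmetry the pairs with $d(y)\le d(x)$, we get $\|\pi_\theta\tilde\mu_\theta\|_2^2\lesssim t^{-2}$. The set $\{M(\pi_\theta\tilde\mu)>A'\}$ has length $\lesssim1/A'$, so its $\pi_\theta\tilde\mu_\theta$-measure is $\lesssim t^{-1}A'^{-1/2}$. Integrating in $\theta$,
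\[
\iint|G_x\setminus G_{\tilde\mu}^{A'}(x')|\,\varphi_{d(x)}(x'-x)\,dx'\,d\mu(x)\lesssim t^{-1}A'^{-1/2}.
\]
Thus $X=\{x':|G^{A'}_{\tilde\mu}(x')|\ge t/32\}$ has $\tilde\mu(X^c)\lesssim t^{-2}A'^{-1/2}$. Take $A'=Ct^{-6}$ and apply \eqref{e:vitali} to $\tilde\mu|_{X^c}$. After discarding further squares of total side length at most $n/4$, we have $\alpha_{\tilde\mu|_X}(Q)\ge t/4$ on $\cF$. So $\nu=c\tilde\mu|_X$ is $(Ct^{-6},t/32)$-good, and
\[
\alpha_\nu(Q)\gtrsim t\ \text{ for }Q\in\cF,\qquad\sum_{Q\in\cF}\ell(Q)\ge n/2.
\]

\smallskip
{\it Counting.} For $Q\in\cF$, apply Lemma \ref{l:flat} with $\Theta=1$ and $ct$ in place of $t$; linear growth gives \eqref{e:energy}. The resulting $\psi$ is supported in a square $S$ of one of the nine lattices with $\ell(S)\approx D\ell(Q)$. Lemma \ref{l:haar} with $\tau=cD^{-3}$ yields
\[
\ell(Q)\lesssim D^5\sum_{P\subseteq S:\ a_\nu(P)>\tau}\frac{\ell(P)}{\ell(S)}\|\Delta_P\|_2^2.
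\]
Each $S$ arises from $\lesssim D^2$ squares $Q$, and $\sum_{S\supseteq P}\ell(P)/\ell(S)\le2$. Summing over $Q$ and using Lemma \ref{l:main} in each lattice,
\[
n\lesssim D^7\sum_{P:\ a_\nu(P)>\tau}\|\Delta_P\|_2^2\le t^{-C/t}.
\]
This proves Theorem II.

\begin{proof}[Proof of Corollary \ref{c:wolff}]
Let $\nu$ come from Theorem I with exponent $p'=2+\frac23(p-2)$. Porosity and the conclusion are both invariant under linear maps. So it suffices to show $\sum_Q\Theta(Q)^p\nu(Q)<\infty$, where $\Theta(Q)=\nu(Q)/\ell(Q)$. Constants may now depend on $p$ and the porosity.

We have $\alpha_\nu(Q)\gtrsim\Theta(Q)$. Indeed, suppose $c_0\cH^1|_V$ approximates $\nu$ in $B_Q$ with error $\alpha\ell(Q)^2$. Test with a function supported in $B(z_Q,\ell(Q))$ that is at least $\ell(Q)/4$ on $Q$. This gives $\Theta(Q)\lesssim\alpha$ if $V$ misses that disc, and $\Theta(Q)\lesssim\alpha+c_0$ otherwise. In the second case, porosity provides a disc in $B_Q$ of comparable radius that is centered on $V$ and has no mass, so $c_0\lesssim\alpha$.

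To secure \eqref{e:energy}, we discard squares dominated by their neighbors, an idea taken from \cite{JNRT20}. Define $e(S)$ and $Z_i(S)$ by
\[
e(S)^2=\ell(S)^{-3/2}\iint_{(3S)^2}\frac{d\nu\,d\nu}{|x-y|^{1/2}},\qquad Z_i(S)=\sum_P\frac{\Theta(P)^p\nu(P)}{\ell(S)},
\]
where $P\subseteq3S$ and $\ell(P)=2^{-i}\ell(S)$. By H\"older's inequality and the bound $\nu(3S)/\ell(S)\lesssim Z_0^{1/(p+1)}$,
\[
e(S)^2\lesssim\sum_{i\ge0}2^{-i/2}\sum_P\frac{\Theta(P)\nu(P)}{\ell(S)}\lesssim\sum_{i\ge0}2^{-i/2}(Z_i+Z_0)^{2/(p+1)}.
\]
Let $w(Q)=\min(1,\ell(Q))^\beta$ with $0<\beta\le1/4$, so that $\Sigma=\sum w(Q)\Theta(Q)^p\nu(Q)$ is finite. Since $\nu(S)\lesssim e(S)\ell(S)$, Jensen's inequality gives $\sum w(S)e(S)^p\nu(S)\lesssim\Sigma$, uniformly in $\beta$.

Call $Q$ {\it regular} if, for every $j\ge0$, its $j$th ancestor $S$ has $e(S)\le K2^{j/8}\Theta(Q)$. The other squares contribute at most
\[
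K^{-p}\sum_j2^{-jp/8}\sum_Sw(S)e(S)^p\nu(S)\le\Sigma/2
\]
to $\Sigma$, if $K$ is a large constant. Letting $\beta\to0$, we see that it is enough to sum over regular squares.

For regular $Q$, Lemma \ref{l:flat} applies with $\Theta=\Theta(Q)$ and a fixed $t$. The function $\psi$ is supported in a square $S$ of one of the nine lattices, with $\ell(S)\approx\ell(Q)$ and $\nu(S)\lesssim\nu(Q)$. By Lemma \ref{l:haar} with $\tau=c\Theta^{3/2}$,
\[
\Theta^p\nu(Q)\lesssim\Theta^{p-2}\sum_{P\subseteq S:\ a_\nu(P)>\tau}\frac{\ell(P)}{\ell(S)}\|\Delta_P\|_2^2\lesssim\sum_{P\subseteq S}\frac{\ell(P)}{\ell(S)}\,a_\nu(P)^{p'}\ell(P).
\]
The sum over $Q$ is finite by Theorem I.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:flat}]
This is a quantitative form of the argument of Jaye and Nazarov \cite{JN14} for reflectionless measures, which rests on an identity of Melnikov, Poltoratski, and Volberg \cite{MPV08}.

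Normalize so that $z_Q=0$ and $\ell=\Theta=1$; from here on the only size bound we use is \eqref{e:energy}. Let $B_r=B(0,r)$, and write $X\preceq Y$ if $X\le t^{-C}Y$ with $C$ absolute. Then $\nu(B_r)\preceq r^{9/8}$ for $r\ge1$, and $\nu(B_2)\ge t/2$. Take a $1$-Lipschitz $\chi$ with $1_{B_2}\le\chi\le1_{B_3}$, and set
\[
c_0=\langle\cC\nu,\chi\rangle\Big/\int\chi\,d\nu,\qquad F=\cC\nu-c_0.
\]
We regard $F$ as a function on the plane, and norms below are with respect to area.

For $r\ge3$, the gradient of $\cC(\nu|_{B_{2r}^c})$ is $\preceq r^{-7/8}$ on $B_r$, while
\[
\int_{B_r}|\cC(\nu|_{B_{2r}})|^2\lesssim\iint_{B_{2r}^2}\log\frac{Cr}{|x-y|}\,d\nu\,d\nu\preceq r^{9/4}.
\]
Also $|c_0-\cC(\nu|_{B_6^c})(0)|\preceq1$. Comparing means over dyadic radii gives the first estimate in
\begin{equation}\label{e:F}
r^{-2}\int_{B_r}|F|^2\preceq r^{1/4},\qquad\|F(\cdot+z)-F\|_{L^2(B_{10})}\preceq|z|^{1/4}\quad(|z|\le1).
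\end{equation}
The second follows from Plancherel's theorem, since \eqref{e:energy} bounds $\int|\widehat{\nu|_{B_{30}}}(\xi)|^2|\xi|^{-3/2}d\xi$.

For $u\in C_c^\infty$, partial fractions and the formula $\int\frac{\bar\partial u(z)}{z-x}=-\pi u(x)$ give
\[
\int F^2\,\bar\partial u=-2\pi\Big(\langle\cC\nu,u\rangle-c_0\int u\,d\nu\Big)=-2\pi\langle\cC\nu,\psi\rangle,
\]
where $\psi=u-\chi\int u\,d\nu/\int\chi\,d\nu$ has mean zero.

Let $\rho$ be a large power of $t$, to be chosen. Put $r=\rho^{-24}$ and $D=r^8$, and suppose the conclusion fails. Then $|\int F^2\bar\partial u|\preceq r^3\Lip(u)/D$ whenever $u$ is supported in $B_{2r}$. So $g=F^2*\varphi_{1/r}$ has $|\bar\partial g|\preceq r^{-2}$ on $B_r$, and the mean of $|g|$ on $B_r$ is $\preceq r^{1/4}$. By the Cauchy--Pompeiu formula, $|g-g(0)|\preceq r^{-3/4}$ on $B_5$. Write $g(0)=\lambda^2$. With \eqref{e:F} we obtain
\[
\int_{B_5}|F^2-\lambda^2|\preceq r^{-1/4}=\rho^6.
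\]

Rotating the plane, we may assume $\lambda\ge0$. Write $F=v+iw$. Since $\min_\pm|F\pm\lambda|^2\le|F^2-\lambda^2|$, both $w$ and $|v|-\lambda$ have norm $\preceq\rho^3$ in $L^2(B_5)$. The equation $\bar\partial F=\pi\nu$ reads
\[
\partial_2v=-\partial_1w,\qquad\partial_1v=\partial_2w+2\pi\nu.
\]
On $[-2,2]^2$ we have $|\nabla(w*\varphi_\rho)|\preceq\rho$. As $\nu\ge0$, it follows that $|v*\varphi_\rho-m(x_1)|\preceq\rho$ there for some nondecreasing function $m$. By \eqref{e:F}, both $v-m$ and $|m|-\lambda$ have norm $\preceq\rho^{1/4}$ in $L^2([-2,2]^2)$. Since $m$ changes sign at most once, there is $s$ with
\[
\|F-\lambda\operatorname{sgn}(x_1-s)\|_{L^2([-2,2]^2)}\preceq\rho^{1/4}.
\]
Apply $\bar\partial$ and test against $1$-Lipschitz functions supported in $B_2$. This compares $\nu$ with $\frac\lambda\pi\cH^1|_{\{x_1=s\}}$ and gives $\alpha_\nu(Q)\preceq\rho^{1/4}$. If $\rho$ is a large enough power of $t$, this contradicts $\alpha_\nu(Q)\ge t$.
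\end{proof}

\end{document}
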